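\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{times}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\td}{\tilde}

\title[A quantitative form of Pugh--Shub theory]{Concentration, summability of correlations, and a quantitative form of Pugh--Shub theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

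\begin{document}

\begin{abstract}
We prove an exponential moment inequality of Azuma--Hoeffding type for H\"older observables of every accessible, center-bunched, volume-preserving partially hyperbolic $C^{1+\beta}$ diffeomorphism. Nothing is assumed about the dimension, the integrability, or the Lyapunov exponents of the center. It follows that correlations are $p$-summable for some $p<\infty$, that large deviations are exponentially rare along any set of times, and that a set of volume $v$ is $\epsilon$-equidistributed at all but $O(\epsilon^{-p}\log(1/v))$ times.
\end{abstract}
\maketitle

\section{Introduction}

The program begun in \cite{GPS, PS} derives statistical properties of a volume-preserving partially hyperbolic diffeomorphism from accessibility. Its most general result is due to Burns and Wilkinson \cite{BW}: an essentially accessible, center-bunched $C^2$ diffeomorphism is ergodic and has the $K$-property. Brown \cite{Br} proved that stable holonomies inside center-stable manifolds are $C^{1+\text{H\"older}}$ under a stronger bunching condition, and used this to extend the theorem to $C^{1+\beta}$ diffeomorphisms. These proofs rest on Lebesgue density points and give no rate.

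Rates are known when more is assumed about the center. Examples include compact group extensions \cite{D2}, mostly contracting diffeomorphisms \cite{D1}, and perturbations of time-one maps of generic volume-preserving $3$-dimensional Anosov flows \cite{TZ}. Concentration inequalities are known for systems modeled by Young towers \cite{CG}. To our knowledge, no rate in the ergodic theorem or in mixing has been derived from accessibility and center bunching alone.

This paper gives such rates. We show that there are $q>1$ and $C>0$ with
$$\int \exp\Big(\sum_j \chi_j\circ f^j\Big)\,dm\le \exp\Big(C\sum_j\|\chi_j\|_{C^\alpha}^q\Big)$$
for all H\"older functions $\chi_j$ of mean zero. Independent random variables satisfy this inequality with $q=2$. One consequence is that the $N$th largest correlation between two H\"older observables is polynomially small in $N$. Another is that ergodic averages along any sequence of distinct times converge almost everywhere at a polynomial rate. For $C^2$ maps our bunching condition is that of \cite{BW}, and for $C^{1+\beta}$ maps it is weaker than that of \cite{Br}. Accessibility cannot be weakened to essential accessibility; see Remark \ref{rem:ess}.

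The starting point is that the H\"older regularity of the derivative in Brown's theorem is a power saving, which the density point argument does not use. We prove a version of this power saving for the true foliations, on thin sets modeled on the juliennes of \cite{PS, BW}. It lets us carry a small Gaussian along an $su$-path with polynomially small error. Two Gaussians carried to the same point overlap by a definite amount, and a Doeblin argument run through the scales replaces the density theorem. The outcome is that a measure which is almost invariant along both foliations is polynomially close to the volume. (Invariance along both foliations is also the theme of \cite{ASV}.) By duality, a H\"older function is then nearly dominated by the sum of a forward and a backward martingale increment. Sums of this kind go back to Lyons and Zheng \cite{LZ} in the theory of reversible Markov processes.

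Two things are not proved here. We do not remove center bunching, as the Pugh--Shub conjecture asks. Also, $p$-summability bounds the number of times at which a correlation is large, but not how late those times occur. Our bounds at each individual time involve an entropy defect or the growth of the center. They are polynomial when, for instance, the center is conformal or grows polynomially, and we do not know whether they always are.

Section \ref{sec:statement} states the main result, Theorem \ref{thm:main}, and the estimate on almost invariant measures behind it, Theorem \ref{thm:defect}. The latter is proved in Section \ref{sec:proof}. In Section \ref{sec:conc} we deduce Theorem \ref{thm:main} and its corollary, and Section \ref{sec:times} treats individual times.

\section{Statement of main theorem}\label{sec:statement}

\subsection{Setup}\label{sec:setup}
Let $M$ be a closed connected $d$-manifold with a smooth probability volume $m$. Let $f\colon M\to M$ be a $C^{1+\beta}$ diffeomorphism preserving $m$, where $0<\beta\le 1$; for $\beta=1$ this means that $Df$ is Lipschitz. We make three standing assumptions.

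First, $f$ is \emph{partially hyperbolic}. That is, there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, a smooth Riemannian metric, and positive continuous functions $\nu,\hat\nu,\gamma,\hat\gamma$ with $\nu,\hat\nu<1$ and
\begin{equation}\label{eq:ph}
\|Df\,v^s\|<\nu<\gamma<\|Df\,v^c\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Df\,v^u\|
\end{equation}
for all unit vectors $v^\star\in E^\star$. Second, $f$ is \emph{center bunched}:
\begin{equation}\label{eq:bunch}
\max\{\nu,\hat\nu\}^\beta<\gamma\hat\gamma .
\end{equation}
Third, $f$ is \emph{accessible}: any two points are joined by a finite chain of arcs, called legs, each lying in a leaf of the stable foliation $W^s$ or of the unstable foliation $W^u$. We write $W^\star(x,R)$ for the closed ball of radius $R$ about $x$ in its leaf.

We use the following classical facts \cite{BP, HPS, PSW, Pe}. Each of $W^s$ and $W^u$ has finitely many foliation boxes, with plaques of diameter less than $1$. Each box contains a compact \emph{core}, and the interiors of the cores cover $M$. There is a $0<\theta\le\beta$ such that:
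\begin{enumerate}
\item the bundles $E^\star$, and the local holonomies between smooth transversals, are $\theta$-H\"older;
\item each box carries a positive $\theta$-H\"older function $h$ and a measure $\bar m$ on its set of plaques such that, for $G$ supported in the box,
$$\int G\,dm=\int\langle G\rangle_P\,d\bar m(P),\qquad\text{where }\ \langle G\rangle_P:=\int_P G\,h\,d\mathrm{vol}_P;$$
\item if $G$ is Lipschitz and compactly supported in a box, then $\langle G\rangle_P$, viewed as a function on the box, has $\theta$-H\"older norm at most $C\|G\|_{\Lip}$.
\end{enumerate}
The norms $\|\cdot\|_{C^\alpha}$ and $\|\cdot\|_{\Lip}$ include the supremum norm. Fix $0<\alpha\le 1$. The letters $C$ and $c$ denote positive constants that depend only on $f$ and $\alpha$ and may change from line to line.

For a probability measure $\mu$ on $M$ set
$$d_\alpha(\mu,m):=\sup\Big\{\int\chi\,d\mu:\ \|\chi\|_{C^\alpha}\le 1,\ \int\chi\,dm=0\Big\}.$$
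Set $\Ent(\mu):=\int\log(d\mu/dm)\,d\mu$ if $\mu\ll m$, and $\Ent(\mu):=\infty$ otherwise.

\subsection{Concentration and summability of correlations}

\begin{theorem}\label{thm:main}
There are $1<q\le 2$ and $C>0$ such that, for every finite set $J\subset\Z$ and all $\alpha$-H\"older functions $\chi_j$, $j\in J$, with $\int\chi_j\,dm=0$,
$$\int \exp\Big(\sum_{j\in J} \chi_j\circ f^j\Big)\,dm\le \exp\Big(C\sum_{j\in J}\|\chi_j\|_{C^\alpha}^q\Big).$$
\end{theorem}

Let $p=q/(q-1)$.

\begin{corollary}\label{cor:main}
Let $\|\chi\|_{C^\alpha}\le1$ and $\int\chi\,dm=0$.
\begin{enumerate}[label=(\alph*)]
\item For every probability measure $\mu$,
$$\sum_{n\in\Z}d_\alpha(f^n_*\mu,m)^p\le C\,\Ent(\mu).$$
In particular, if $\mu$ is normalized volume on a set $B$, then $d_\alpha(f^n_*\mu,m)\le\epsilon$ for all but $C\epsilon^{-p}\log(1/m(B))$ integers $n$.
\item For every $\psi\in L^2(m)$,
$$\sum_{n\in\Z}\Big|\int\psi\cdot\chi\circ f^n\,dm\Big|^p\le C\|\psi\|_{L^2}^p.$$
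\item For every finite $J\subset\Z$, all real $a_j$ with $|a_j|\le1$, and every $\epsilon>0$,
$$m\Big\{\Big|\sum_{j\in J}a_j\,\chi\circ f^j\Big|>\epsilon|J|\Big\}\le 2\exp(-c\,\epsilon^p|J|).$$
In particular, for any sequence of distinct integers $n_k$ and almost every $x$,
$$\frac1N\sum_{k=1}^N\chi(f^{n_k}x)=O\big((N^{-1}\log N)^{1/p}\big).$$
\end{enumerate}
\end{corollary}

Theorem \ref{thm:main} will follow from a statement about single measures. For continuous $\phi$ put
$$\osc^u\phi(x):=\max\{|\phi(y)-\phi(x)|:y\in W^u(x,1)\}.$$
Let $\DD^u$ be the set of functions $g$ with $\|g\|_{C^\theta}\le1$ such that
\begin{equation}\label{eq:div}
\Big|\int g\,\phi\,dm\Big|\le\int\osc^u\phi\,dm\qquad\text{for every continuous }\phi.
\end{equation}
Define $\DD^s$ in the same way using $W^s$. Both sets are convex, symmetric, and compact in $C^0(M)$. The \emph{defect} of a probability measure $\mu$ is
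$$\delta(\mu):=\max\Big\{\int g\,d\mu:\ g\in\DD^u+\DD^s\Big\}.$$
Taking $\phi=1$ in \eqref{eq:div} shows that $\delta(m)=0$.

\begin{theorem}\label{thm:defect}
Every probability measure $\mu$ on $M$ satisfies $d_\alpha(\mu,m)\le C\,\delta(\mu)^c$.
\end{theorem}

The measure $\mu$ is not assumed to be invariant or absolutely continuous.

\section{Proof of Theorem \ref{thm:defect}}\label{sec:proof}

Fix $\mu$ and write $\delta=\delta(\mu)$. Throughout this section $r>0$ is small, and
$$A:=\log(1/r),\qquad Q(r):=\sup_x\, r^{-d}\mu(B(x,r)).$$
Powers of $A$ are absorbed into factors $r^c$ without comment. We write $\EE$ for any quantity bounded in absolute value by $r^cQ(r)+r^{-C}\delta$.

\subsection{Plaque integrals and related notation}
The defect enters only through the following comparison.

\begin{lemma}\label{lem:compare}
Let $G$ and $G'$ be Lipschitz functions supported in the core of a stable or unstable box. If $\langle G\rangle_P\le\langle G'\rangle_P$ for every plaque $P$, then
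$$\int G\,d\mu\le\int G'\,d\mu+C\big(\|G\|_{\Lip}+\|G'\|_{\Lip}\big)\,\delta .$$
\end{lemma}
\begin{proof}
Fix a Lipschitz function $\omega\ge0$, compactly supported in the box, with $\langle\omega\rangle_P\ge1$ for every plaque meeting the core. Set
$$g=G-G'+\frac{\langle G'-G\rangle_P}{\langle\omega\rangle_P}\,\omega,$$
with $g=0$ on plaques that miss the core. Then $g\ge G-G'$, and $\|g\|_{C^\theta}\le C(\|G\|_{\Lip}+\|G'\|_{\Lip})$. Every plaque integral of $g$ vanishes, so $|\int g\phi\,dm|\le\|g\|_{C^0}\int\osc^\star\phi\,dm$, where $W^\star$ is the foliation in question. Thus $g\in\|g\|_{C^\theta}\DD^\star$, and the lemma follows.
\end{proof}

Choose constants $0<\ell_0\ll\ell_1\ll1$, so small in particular that every ball of radius $\ell_1$ lies in a core for each foliation. Fix $x\in M$ and $x'\in W^s(x,\ell_0)$. Write $\nu_k=\prod_{j=0}^{k-1}\nu(f^jx)$, and define $\hat\nu_k,\gamma_k,\hat\gamma_k$ similarly. We use the charts $\exp_{f^kx}$ and write $f_k$ for $f$ in these charts. For a point $y$, let $y_k\in T_{f^kx}M$ be the coordinate of $f^ky$, and let $y_k^u$ be its component in $E^u(f^kx)$. Thus $x_k=0$, and $|x'_k|\le C\ell_0\nu_k$ for $k\ge0$.

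Fix $\sigma<1$, close to $1$, with $\nu^\beta\le\sigma\gamma\hat\gamma$, $\nu\le\sigma\gamma$, and $\hat\nu\le\sigma\hat\gamma$. We use the persistence of dominated splittings in the following form. Every sequence of linear maps $(D_k)_{k\in\Z}$ with $\|D_k-Df_k(0)\|\le C\ell_1^\beta$ has an invariant splitting, close to the given one, which satisfies \eqref{eq:ph} with the rates along the orbit of $x$. If $(D_k)$ is replaced by another such sequence $(D'_k)$, the splitting at time $k$ moves by at most $C\sum_j\sigma^{|j-k|}\|D_j-D'_j\|$. The center-stable space at time $k$ depends only on the $D_j$ with $j\ge k$.

Since $\nu<\gamma\hat\gamma$ and $\nu<\gamma$, there is an $a>0$ with $\hat\gamma^{-1}\le(\gamma/\nu)^{1-2a}$. Let $n$ be the first integer with $\nu_n/\gamma_n\le r^{1+a}$, and put $\eta=A^2r/\hat\gamma_n$. Then
\begin{equation}\label{eq:scales}
cA\le n\le CA,\qquad r/\hat\gamma_k\le Cr^a\ \ (0\le k\le n),\qquad \nu_n\le r^a\eta .
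\end{equation}
Define the \emph{layer}
$$T:=\{y:\ |y_k|\le\ell_1\text{ for }0\le k\le n,\text{ and }|y_n^u|\le3\eta\}.$$

\subsection{An auxiliary lemma}
On the layer, the stable holonomy acts linearly on center coordinates, up to a power saving. This is the analogue of the main theorem of \cite{Br} that we need.

\begin{lemma}\label{lem:linear}
There is a linear map $L\colon E^c(x)\to E^c(x')$, independent of $r$ and with $\|L^{\pm1}\|\le2$, such that the following hold whenever $Ar\le R\le r^{\theta/2}$.
\begin{enumerate}[label=(\roman*)]
\item If $z\in\{x,x'\}$ and $y=\exp_zv\in T$ with $|v|\le R$, then $|v^u|\le r^cR$ and
$$|y_k-z_k|\le CAR/\hat\gamma_k\qquad(0\le k\le n).$$
\item If $y=\exp_xv$ and $y'=\exp_{x'}v'$ lie in $T$ and on the same stable plaque, and $|v|,|v'|\le R$, then $|v'^c-Lv^c|\le r^cR$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $w_k=y_k-z_k$ and
$$D_k=\int_0^1Df_k(z_k+tw_k)\,dt\qquad(0\le k<n),$$
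so that $w_{k+1}=D_kw_k$. Extend the sequence by $D_k=Df_k(z_k)$ for $k\ge n$ and $D_k=Df_k(0)$ for $k<0$. Write $w_k=\td w_k^{cs}+\td w_k^u$ in its invariant splitting. Then $|\td w_k^{cs}|\le CR/\hat\gamma_k$. By \eqref{eq:scales} we have $|w_n^u|\le4\eta\le4AR/\hat\gamma_n$, and hence $|\td w_n^u|\le CAR/\hat\gamma_n$. Iterating backward gives
$$|\td w_k^u|\le CAR\,\sigma^{n-k}/\hat\gamma_k .$$
This proves the bound on $w_k$, and shows that $|\td w_0^u|\le r^cR$.

There is a $c_0>0$ such that $|w_k|\le C^kR\le r^{\theta/4}$ for $0\le k\le c_0A$. Therefore
\begin{equation}\label{eq:early}
\|D_k-Df_k(z_k)\|\le r^c\qquad(0\le k\le c_0A).
\end{equation}
So the center-stable space of $(D_k)$ at time $0$ is $r^c$-close to $E^{cs}(z)$, and $|v^u|\le r^cR$.

(ii) We identify $T_{x'}M$ with $T_xM$ by the derivative of the chart. Let $\pi_k$ be the projection to $E^c(f^kx)$ along $E^s\oplus E^u$, and set
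$$\Pi_k=\big(Df^k|E^c(x)\big)^{-1}\,\pi_k\,Df_{k-1}(x'_{k-1})\cdots Df_0(x'_0).$$
Since $\pi_{k+1}Df_k(0)=Df_k(0)\pi_k$, on $E^c(x')$ we have
$$\|\Pi_{k+1}-\Pi_k\|\le C\gamma_k^{-1}\,\|Df_k(x'_k)-Df_k(0)\|\,\hat\gamma_k^{-1}\le C\ell_0^\beta\sigma^k.$$
So $\Pi_k|E^c(x')$ converges at the rate $\sigma^k$ to a map close to an isometry. We define $L^{-1}$ to be this limit. On $E^s(x')$ we have $\|\Pi_k\|\le C\nu_k/\gamma_k\le C\sigma^k$.

Let $(w_k,D_k)$ and $(w'_k,D'_k)$ be as in (i) for the pairs $(x,y)$ and $(x',y')$. Since $y$ and $y'$ are on one stable plaque, $|y_k-y'_k|\le C\nu_k$. Hence
$$|w_n-w'_n|\le C\nu_n,\qquad \|D_k-D'_k\|\le C\nu_k^\beta\quad(0\le k<n).$$
Let $\td\pi_k$ be the center projections for the sequence $(D_k)$, and let $\td D_k$ be the restriction of $D_{k-1}\cdots D_0$ to its center space. Put $e_k=\td D_k^{-1}\td\pi_kw'_k$. By (i) and the bunching condition,
$$|e_{k+1}-e_k|=\big|\td D_{k+1}^{-1}\td\pi_{k+1}(D'_k-D_k)w'_k\big|\le CAR\,\frac{\nu_k^\beta}{\gamma_k\hat\gamma_k}\le CAR\,\sigma^k .$$
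Also $\td D_n^{-1}\td\pi_nw_n=\td\pi_0w_0$, so $|e_n-\td\pi_0w_0|\le C\nu_n/\gamma_n\le Cr^{1+a}$. Thus
\begin{equation}\label{eq:duhamel}
|e_k-\td\pi_0w_0|\le CAR\,\sigma^k+Cr^{1+a}\qquad(0\le k\le n).
\end{equation}

By \eqref{eq:early} and (i), there is a $c_1>0$ such that $|v'^u|\le r^{c_1}R$ and such that, for $0\le k\le c_0A/2$, the maps $D_k$, $D'_k$, $\td\pi_k$ are $r^{c_1}$-close to $Df_k(0)$, $Df_k(x'_k)$, $\pi_k$. For these $k$ we get
$$|e_k-L^{-1}v'^c|\le C^kr^{c_1}R+C\sigma^kR,\qquad |\td\pi_0w_0-v^c|\le Cr^{c_1}R.$$
Take $k=\lfloor c_2A\rfloor$, with $c_2>0$ so small that $C^k\le r^{-c_1/2}$, and combine with \eqref{eq:duhamel}.
\end{proof}

\subsection{Step 1: Moving a Gaussian along one leg}
Let $\Sigma$ be a positive definite operator on $E^c(x)$. Consider the centered Gaussian vector in $T_xM$ whose three components are independent, with covariance $I$ in $E^s(x)$ and $E^u(x)$ and covariance $\Sigma$ in $E^c(x)$. Let $\Gamma_\Sigma$ be its density with respect to the Lebesgue measure on $T_xM$ determined by $m$. Define
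$$K_{x,r,\Sigma}(\exp_xv)=r^{-d}\,\Gamma_\Sigma(v/r),$$
cut off smoothly between $|v|=Ar$ and $|v|=2Ar$, and put
$$\rho(x,r,\Sigma):=\int K_{x,r,\Sigma}\,d\mu .$$
All covariances below have $\|\Sigma^{\pm1}\|$ bounded by a constant depending only on $f$. The cutoff therefore changes $K_{x,r,\Sigma}$ by less than any power of $r$. For $\mu=m$ we have $\rho=1+O(r^c)$.

\begin{proposition}\label{prop:leg}
If $x'\in W^s(x,\ell_0)\cup W^u(x,\ell_0)$, there is a linear map $L\colon E^c(x)\to E^c(x')$ with $\|L^{\pm1}\|\le2$ such that
$$\rho(x,r,\Sigma)=\rho(x',r,L\Sigma L^*)+\EE .$$
\end{proposition}
\begin{proof}
Replacing $f$ by $f^{-1}$ if necessary, assume $x'\in W^s(x,\ell_0)$, and take $L$ from Lemma \ref{lem:linear}. Write $K_x$ and $K_{x'}$ for the two kernels. We compress each kernel into the layer along unstable plaques, and then compare the results along stable plaques.

Fix Lipschitz functions $\kappa,\hat\kappa\colon[0,\infty)\to[0,1]$. We require $\kappa=1$ on $[0,\frac12]$ and $\kappa=0$ on $[1,\infty)$, and $\hat\kappa=1$ on $[0,2]$ and $\hat\kappa=0$ on $[3,\infty)$. Put $F(y)=\kappa(|y_n^u|/\eta)$ and $\hat F(y)=\hat\kappa(|y_n^u|/\eta)$ on $T$, and $F=\hat F=0$ elsewhere. Fix constants $1\ll C_1\ll C_2$, and for $z\in\{x,x'\}$ let $B_z=B(z,C_2Ar)$.

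\smallskip
\emph{Unstable plaques.} By Lemma \ref{lem:linear}(i) and \eqref{eq:scales}, the orbit of a point $\exp_zv\in T\cap B_z$ stays within $r^c$ of the orbit of $z$ up to time $n$, and $|v^u|\le r^{1+c}$. In particular, $F$ and $\hat F$ are $r^{-C}$-Lipschitz on $B_z$.

Let $P$ be an unstable plaque meeting $B(z,C_2Ar/10)$, and apply the graph transform to $P\cap B_z$ along the orbit of $z$. The center-stable offset of the graph at time $k$ is at most $CAr/\hat\gamma_k$, while its radius grows exponentially faster than $1/\hat\gamma_k$. Since $n\ge cA$, the image $f^n(P\cap B_z\cap T)$ is a graph over the whole ball of radius $3\eta$ in $E^u(f^nx)$. Its slope is $O(r^c)$. The unstable Jacobian of $f^n$ on $P\cap B_z\cap T$ equals its value at $z$ up to a factor $1+O(r^c)$. Hence $\langle F1_{B_z}\rangle_P$ is independent of $P$ up to a factor $1+O(r^c)$, and $\langle\hat F1_{B_z}\rangle_P$ is comparable to it.

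Apart from the cutoff, $K_z(\exp_zv)$ is the product of $r^{-d}b_z(v^{cs}/r)$ and a standard Gaussian density in $v^u/r$. Here $b_z$ is a Gaussian function on $E^{cs}(z)$, which we now cut off between radii $A$ and $2A$. For $y=\exp_zv\in B_z$ define
$$G_z(y)=Z_z\,b_z(v^{cs}/r)\,F(y),$$
and let $G_z=0$ off $B_z$. The constant $Z_z$ is chosen so that $G_z$ and $K_z$ have the same integral on the unstable plaque of $z$. Then $r^C\le Z_z\le r^{-C}$, and $G_z$ is $r^{-C}$-Lipschitz on $M$.

Let $\hat K_z$ be an $r^{-C}$-Lipschitz function with values in $[0,r^{-d}]$, equal to $r^{-d}$ on $B_z$ and supported in the ball of twice the radius. Then $\int\hat K_z\,d\mu\le A^CQ(r)$. Along $P\cap B_z$, the quantities $v^{cs}/r$ and $h$ vary by $O(r^c)$, and the slope of $P$ over $E^u(z)$ is $O(r^c)$. Consequently
$$|\langle G_z\rangle_P-\langle K_z\rangle_P|\le r^c\langle\hat K_z\rangle_P$$
for every unstable plaque $P$. Lemma \ref{lem:compare}, used in both directions, gives
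\begin{equation}\label{eq:compress}
\int G_z\,d\mu=\int K_z\,d\mu+\EE .
\end{equation}
Define $\hat G$ like $G_x$, with the same constant $Z_x$, but with $\hat F$ in place of $F$ and a bump function in place of $b_x$. This bump function equals $1$ up to radius $C_1A$ and vanishes beyond radius $2C_1A$. Then $\langle\hat G\rangle_P\le C\langle\hat K_x\rangle_P$ for every unstable plaque, so
\begin{equation}\label{eq:hatG}
\int\hat G\,d\mu\le A^CQ(r)+r^{-C}\delta .
\end{equation}

\smallskip
\emph{Stable plaques.} Work in a stable box whose core contains $B(x,\ell_1)$. Let $P$ be a plaque meeting the support of $G_x$ or of $G_{x'}$. Any two points $y,\bar y\in P\cap B(x,3\ell_0)$ satisfy $|y_k-\bar y_k|\le C\ell_0\nu_k$ for $0\le k\le n$. By \eqref{eq:scales}, all these points lie in $T$, the function $\hat F$ equals $1$ on them, and $F$ varies by $O(r^c)$ on them.

Let $y=\exp_xv$ and $y'=\exp_{x'}v'$ be the points of $P$ with $v^s=0$ and $v'^s=0$. One of $|v|,|v'|$ is $O(Ar)$. Since the holonomy is H\"older, the other is $O((Ar)^\theta)$. Apply Lemma \ref{lem:linear} with $R=Ar+|v|+|v'|$. It gives
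$$|v^u|+|v'^u|+|v'^c-Lv^c|\le3r^cR.$$
This forces $R=O(Ar)$, with a constant independent of $C_1$ and $C_2$. Therefore $|v'^c-Lv^c|\le r^{1+c}$.

Along $P\cap B_z$, the center coordinate divided by $r$ varies by $O(r^c)$. The center factor of $b_{x'}$, composed with $L$, is a constant multiple of the center factor $b^c$ of $b_x$. So there are constants $Y$ and $Y'$ in $[r^C,r^{-C}]$, independent of $P$, with
\begin{align*}
\langle G_x\rangle_P&=Y\big(b^c(v^c/r)F(y)+O(r^c)\big),\\
\langle G_{x'}\rangle_P&=Y'\big(b^c(v^c/r)F(y)+O(r^c)\big),
\end{align*}
and $\langle\hat G\rangle_P\ge cY$. With $\Theta=Y/Y'$, we obtain
$$|\langle G_x\rangle_P-\Theta\langle G_{x'}\rangle_P|\le r^c\langle\hat G\rangle_P$$
for every stable plaque. By Lemma \ref{lem:compare}, \eqref{eq:compress}, and \eqref{eq:hatG},
$$\int K_x\,d\mu=\Theta\int K_{x'}\,d\mu+(1+\Theta)\,\EE .$$
The number $\Theta$ does not depend on $\mu$. Applying the last identity to $m$, which has defect zero, shows that $\Theta=1+O(r^c)$. Since $\int K_{x'}\,d\mu\le A^CQ(r)$, the proposition follows.
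\end{proof}

\subsection{Step 2: An upper bound for the density}
We first recall a standard consequence of accessibility: there is an $N$ such that any two points are joined by at most $N$ legs of length at most $\ell_0$. Indeed, fix a point, and let $X_N$ be the compact set reached from it by $N$ such legs. By the Baire category theorem, some $X_N$ has interior. The set reached from an open set by one leg of length less than $\ell_0$ is open. Hence the interiors of the sets $X_N$ cover $M$, and compactness gives the claim.

Write $\rho(x,r)=\rho(x,r,I)$. Applying Proposition \ref{prop:leg} at most $N$ times, we find for all $x,y\in M$ a covariance $\Sigma=\Sigma(x,y)$ with
\begin{equation}\label{eq:path}
\rho(x,r)=\rho(y,r,\Sigma)+\EE,\qquad \|\Sigma^{\pm1}\|\le4^N .
\end{equation}

\begin{lemma}\label{lem:upper}
There is a $C_0$ such that $Q(r)\le C$ for all small $r$ with $r^{C_0}\ge\delta$. For these $r$ we have $\EE=O(r^c)$.
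\end{lemma}
\begin{proof}
Comparing Gaussian densities gives $\rho(y,r,\Sigma)\le C\rho(y,2^Nr)$. By Fubini's theorem, $\int\rho(y,2^Nr)\,dm(y)\le C$. Integrating \eqref{eq:path} in $y$ therefore gives $\rho(x,r)\le C+\EE$. Since $Q(r)\le C\sup_x\rho(x,r)$, we get
$$Q(r)\le C+Cr^cQ(r)+Cr^{-C}\delta.$$
As $Q(r)$ is finite, the middle term can be absorbed.
\end{proof}

\subsection{Step 3: Decay of the oscillation}
Let $\Omega(r)=\sup_x\rho(x,r)-\inf_x\rho(x,r)$ and $t=2^{-N-1}$.

\begin{lemma}\label{lem:doeblin}
There is a $0<\tau<1$ such that, for all small $r$ with $(tr)^{C_0}\ge\delta$,
$$\Omega(r)\le(1-\tau)\,\Omega(tr)+Cr^c .$$
\end{lemma}
\begin{proof}
Fix $o\in M$. For $x\in M$ let $\Sigma=\Sigma(x,o)$, and let $\mathcal N_x$ be the centered Gaussian measure on $T_oM$ with covariance $(I\oplus\Sigma\oplus I)-t^2I$. This covariance lies between $t^2I$ and $4^NI$. The density $\Gamma_\Sigma$ is the convolution of $\mathcal N_x$ with the Gaussian density of covariance $t^2I$.

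For $|v|\le A$, the translate of the latter Gaussian by $v$, rescaled by $r$, agrees with $K_{\exp_o(rv),tr,I}$ up to $O(r^{c-d})$ on $B(o,CAr)$. This is because the splitting is H\"older. The Gaussian tails are smaller than any power of $r$. So \eqref{eq:path} and Lemma \ref{lem:upper} give
$$\rho(x,r)=\int\rho(\exp_o(rv),tr)\,d\mathcal N_x(v)+O(r^c).$$
By the bounds on the covariances, there is a $\tau>0$ such that every $\mathcal N_x$ dominates $\tau$ times the Gaussian measure of covariance $t^2I$. When we subtract the formulas for two points $x$, this common part cancels, and the lemma follows.
\end{proof}

\subsection{Step 4: Conclusion}
We may assume that $\delta$ is small. Take any small $r$ with $r^{2C_0}\ge\delta$, and let $k$ be the largest integer with $t^kr\ge r^2$. Then $k\ge c\log(1/r)$, and $\Omega(t^kr)\le C$ by Lemma \ref{lem:upper}. Applying Lemma \ref{lem:doeblin} $k$ times gives
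$$\Omega(r)\le C(1-\tau)^k+Cr^c\le Cr^{c}.$$
Now let $\|\chi\|_{C^\alpha}\le1$ and $\int\chi\,dm=0$. Uniformly in $y$,
$$\int\chi(x)K_{x,r,I}(y)\,dm(x)=\chi(y)+O(r^c).$$
Integrating against $\mu$, we obtain
$$\Big|\int\chi\,d\mu\Big|\le\Big|\int\chi(x)\rho(x,r)\,dm(x)\Big|+Cr^c\le\Omega(r)+Cr^c\le Cr^c .$$
Take $r=\delta^{1/2C_0}$ if $\delta>0$, and let $r\to0$ if $\delta=0$. This proves Theorem \ref{thm:defect}. \qed

\section{Concentration and decay of correlations}\label{sec:conc}

We first restate Theorem \ref{thm:defect} in dual form.

\begin{proposition}\label{prop:dual}
There is a $b>0$ with the following property. If $\|\chi\|_{C^\alpha}\le1$, $\int\chi\,dm=0$, and $0<\epsilon\le1$, then there are $g^u\in\DD^u$ and $g^s\in\DD^s$ with
$$\chi\le\epsilon+C\epsilon^{-b}(g^u+g^s)\quad\text{everywhere on }M.$$
\end{proposition}
\begin{proof}
By Theorem \ref{thm:defect}, there is a $b>0$ such that $\int\chi\,d\mu\le\epsilon+C\epsilon^{-b}\delta(\mu)$ for every probability measure $\mu$. In other words,
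$$\max_\mu\ \min_{g\in\DD^u+\DD^s}\int(\chi-C\epsilon^{-b}g)\,d\mu\le\epsilon .$$
The integral is continuous and affine in each variable, and both variables range over compact convex sets. By the minimax theorem we may exchange the maximum and the minimum. Testing on Dirac masses finishes the proof.
\end{proof}

Elements of $\DD^u$ behave like bounded martingale increments, and the usual proof of Azuma's inequality applies to them.

\begin{lemma}\label{lem:azuma}
Let $(a_j)$ be a finitely supported real sequence. If all $g_j$ lie in $\DD^u$, or all $g_j$ lie in $\DD^s$, then
$$\int\exp\Big(\sum_ja_j\,g_j\circ f^j\Big)\,dm\le\exp\Big(C\sum_ja_j^2\Big).$$
\end{lemma}
\begin{proof}
By symmetry we may assume $g_j\in\DD^u$. A term with $|a_j|>1$ is bounded by $a_j^2$, so we may also assume $|a_j|\le1$. Put $\lambda=(\max\hat\nu)^\theta<1$, and set
$$S_n=\sum_{j<n}a_j\,g_j\circ f^j,\qquad s_n=\sum_{j<n}|a_j|\lambda^{n-j}\le C.$$
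Since $f^{-1}$ contracts unstable leaves, the function $\phi=e^{S_n}\circ f^{-n}$ satisfies $\osc^u\phi\le Cs_n\phi$. Using $e^{a_ng_n}\le1+a_ng_n+a_n^2$ and \eqref{eq:div}, we get
$$\int e^{S_{n+1}}\,dm=\int\phi\,e^{a_ng_n}\,dm\le\big(1+a_n^2+C|a_n|s_n\big)\int e^{S_n}\,dm .$$
Finally, $\sum_n|a_n|s_n\le C\sum_na_n^2$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $a_j=\|\chi_j\|_{C^\alpha}$ and $q=1+1/(2b+1)$. A term with $a_j>1$ is bounded by $a_j^q$, so we may assume $0<a_j\le1$ for all $j\in J$. Apply Proposition \ref{prop:dual} to $\chi_j/a_j$ with $\epsilon=a_j^{1/(2b+1)}$. This gives
$$\chi_j\le a_j^q+Ca_j^{q/2}(g_j^u+g_j^s).$$
Compose with $f^j$, sum over $j$, and exponentiate. The Cauchy--Schwarz inequality separates the unstable terms from the stable terms, and Lemma \ref{lem:azuma} bounds each factor by $\exp(C\sum a_j^q)$.
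\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) This is the duality of Bobkov and G\"otze \cite{BG}. Let $C$ be the constant of Theorem \ref{thm:main}, and let $d_j=d_\alpha(f^j_*\mu,m)$. Choose $\psi_j$ attaining the supremum in the definition of $d_j$. For $S=\sum_{j\in J}a_j\psi_j\circ f^j$ with $a_j\ge0$, Jensen's inequality and Theorem \ref{thm:main} give
$$\sum_{j\in J}a_jd_j=\int S\,d\mu\le\Ent(\mu)+\log\int e^S\,dm\le\Ent(\mu)+C\sum_{j\in J}a_j^q .$$
Take $a_j=(d_j/2C)^{p-1}$ and let $J$ increase to $\Z$.

(b) If $\sum|a_j|^q\le1$, then $S=\sum a_j\chi\circ f^j$ satisfies $\int e^{\pm S}\,dm\le e^C$. Hence $\|S\|_{L^2}\le C$, and so $|\sum_ja_j\int\psi\cdot\chi\circ f^j\,dm|\le C\|\psi\|_{L^2}$. Now use the duality between $\ell^q$ and $\ell^p$.

(c) By Markov's inequality, the measure in question is at most $2\exp((Cs^q-s\epsilon)|J|)$ for every $s>0$. Take $s=(\epsilon/2C)^{p-1}$. The last assertion follows from the Borel--Cantelli lemma.
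\end{proof}

\begin{remark}\label{rem:ess}
Essential accessibility, which suffices for the $K$-property in \cite{BW}, does not suffice here. The obstruction is the Liouville phenomenon for torus extensions; compare \cite{D2}. On $\T^2\times\T^2$ let
$$f(x,y)=(Bx,\,y+\varphi(x)\omega),$$
where $B$ is a hyperbolic automorphism, $\varphi$ is a smooth real function not cohomologous to a constant, and $\omega\in\R^2$ is a Liouville vector with rationally independent coordinates. The center is isometric. Each accessibility class projects onto the base and is saturated by the lines parallel to $\omega$, so $f$ is essentially accessible.

For any $N$ there are arbitrarily large $k\in\Z^2$ with $|k\cdot\omega|\le|k|^{-N}$. The function $\chi=\cos(2\pi k\cdot y)$ has Lipschitz norm $O(|k|)$, and $\int\chi\cdot\chi\circ f^n\,dm\ge1/4$ for $0\le n\le c|k|^N$. So Corollary \ref{cor:main}(b) fails for every $p$.
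\end{remark}

\section{Rates at individual times}\label{sec:times}

In this section $\|\chi\|_{C^\alpha}\le1$ and $\int\chi\,dm=0$. Without further hypotheses, mixing is at least as fast as a power of the rate of convergence in the definition of entropy.

\begin{theorem}\label{thm:entropy}
Let $\PP$ be a finite partition into sets of diameter at most $\epsilon$. Put $\PP_1^n=\bigvee_{j=1}^nf^{-j}\PP$ and $\FF=\bigvee_{j\le0}f^{-j}\PP$. Then
$$\big\|\mathbb E[\chi\circ f^n\mid\FF]\big\|_{L^1}\le\epsilon^\alpha+C\Big(\frac1nH(\PP_1^n)-h(f,\PP)\Big)^{1/p}.$$
\end{theorem}
\begin{proof}
Let $\mu_x$ be the measure that is proportional to $m$ on each atom of $\PP_1^n$ and gives that atom its conditional probability given $\FF$ at $x$. Then
$$\int\Ent(\mu_x)\,dm(x)=H(\PP_1^n)-H(\PP_1^n\mid\FF)=H(\PP_1^n)-n\,h(f,\PP).$$
For $1\le j\le n$, the integral $\int\chi\circ f^j\,d\mu_x$ is within $\epsilon^\alpha$ of $\mathbb E[\chi\circ f^j\mid\FF](x)$. The $L^1$ norm of this conditional expectation is nonincreasing in $j$. Average over $1\le j\le n$, and apply H\"older's inequality and Corollary \ref{cor:main}(a).
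\end{proof}

Letting $n\to\infty$ and then $\epsilon\to0$ recovers the $K$-property. A second bound is in terms of the growth of the center. Put
$$\Lambda_n(y)=\max_{0\le i\le j\le n}\|Df^{j-i}|E^c(f^iy)\|,\qquad\lambda_n=\frac1n\int\log\Lambda_n\,dm .$$

\begin{theorem}\label{thm:growth}
Let $\phi$ be a measurable function with $|\phi|\le1$ that is $\alpha$-H\"older along unstable leaves with constant $1$. Then for $n\ge2$,
$$\Big|\int\phi\cdot\chi\circ f^n\,dm\Big|\le C\Big(\lambda_n+\frac{\log n}n\Big)^{1/2p}.$$
\end{theorem}
\begin{proof}
Let $\phi_j=\phi\circ f^{j-n}$. The integral to be estimated equals $\frac1n\int\sum_{j=0}^{n-1}\phi_j\cdot\chi\circ f^j\,dm$. The oscillation of $\phi_j$ on an unstable plaque is exponentially small in $n-j$. So, at a cost of $C/n$, we may replace $\phi_j$ on each plaque $P$ by its value $a_j(P)$ at the center of $P$. It remains to bound $\frac1n\int\langle|S_P|\rangle_P\,d\bar m(P)$ in each unstable box, where $S_P=\sum_{j=0}^{n-1}a_j(P)\chi\circ f^j$.

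Define $\Lambda$ by $\log\Lambda=1+n\sqrt{\lambda_n}$, and let $X=\{\Lambda_n\le\Lambda\}$. Then $m(M\setminus X)\le\sqrt{\lambda_n}$. Put $\eta=(n\Lambda)^{-C_3}$, with $C_3$ large, and let $B_n(y,\eta)$ denote the Bowen ball for times $0,\dots,n$. Let $J_n(y)$ be the unstable Jacobian of $f^n$ at $y$. We claim that for $y\in P\cap X$,
\begin{equation}\label{eq:bowen}
\mathrm{vol}_P\big(P\cap B_n(y,2\eta)\big)\le C/J_n(y),\qquad m\big(B_n(y,\eta)\big)\ge\eta^C/J_n(y).
\end{equation}
Since $n\eta^\theta\le1$, the Jacobian $J_n$ has bounded distortion on these balls, and the first inequality follows.

For the second, take an unstable plaque passing within $\eta^2$ of $y$. Apply the graph transform along the orbit of $y$, restricting at each step to the unstable ball of radius $\eta/4$. Let $w_j$ be the displacement from the orbit of $y$ of a point that survives until time $j$. As long as $|w_i|\le\eta$ for $i<j$, variation of constants gives
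$$|w_j^{cs}|\le C\Lambda|w_0^{cs}|+C\Lambda n\,\eta^{1+\beta}\le C\Lambda n\,\eta^{1+\theta}\le\eta/4 .$$
By induction the graph transform is defined up to time $n$. So the plaque meets $B_n(y,\eta)$ in volume at least $c\eta^{d}/J_n(y)$. Such plaques have $\bar m$-measure at least $c\eta^{2d}$, since they cover $B(y,\eta^2)$. This proves \eqref{eq:bowen}.

Now let $\epsilon=C_4(n^{-1}\log(n\Lambda))^{1/p}$, with $C_4$ large. Fix $P$, and choose a maximal $(n,2\eta)$-separated subset of $P\cap X\cap\{|S_P|>\epsilon n\}$. The Bowen balls of radius $\eta$ about its points are disjoint. They lie in $\{|S_P|>\epsilon n/2\}$, because $\eta^\alpha\le\epsilon/2$. By \eqref{eq:bowen} and Corollary \ref{cor:main}(c),
$$\mathrm{vol}_P\big(P\cap X\cap\{|S_P|>\epsilon n\}\big)\le C\eta^{-C}\exp(-c\epsilon^pn)\le C/n .$$
Since $|S_P|\le n$, the original integral is at most $C(\epsilon+\sqrt{\lambda_n}+1/n)$.
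\end{proof}

\begin{corollary}\label{cor:poly}
Suppose there is a H\"older function $\varphi$ with $\int\varphi\,dm\le0$ such that
\begin{equation}\label{eq:tame}
\log\|Df^n|E^c(x)\|\le C\log(n+1)+\sum_{j=0}^{n-1}\varphi(f^jx)
\end{equation}
for all $x$ and all $n\ge1$, or suppose the same holds for $f^{-1}$. Then $f$ is polynomially mixing of all orders: for $\|\chi_i\|_{C^\alpha}\le1$ and $n_1<\dots<n_k$,
$$\Big|\int\prod_{i=1}^k\chi_i\circ f^{n_i}\,dm-\prod_{i=1}^k\int\chi_i\,dm\Big|\le C_k\,\min_i(n_{i+1}-n_i)^{-c}.$$
\end{corollary}
\begin{proof}
We may assume that \eqref{eq:tame} holds for $f$. Apply Corollary \ref{cor:main}(c) to $\varphi-\int\varphi\,dm$ on each subinterval of $[0,n]$. Outside a set of measure $1/n$, all the resulting sums are at most $n^{1-c}$. Since $\log\Lambda_n\le Cn$ everywhere, we get $\lambda_n\le Cn^{-c}$.

The function $\prod_{i<k}\chi_i\circ f^{n_i-n_{k-1}}$ is bounded by $1$ and is $\alpha$-H\"older along unstable leaves with constant at most $k$. Apply Theorem \ref{thm:growth} to it and to $\chi_k-\int\chi_k\,dm$, and induct on $k$.
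\end{proof}

Condition \eqref{eq:tame} holds with $\varphi=0$ if the center grows polynomially. If the center is uniformly quasiconformal, it holds for $f$ or $f^{-1}$, with $\varphi$ a multiple of the logarithm of the center Jacobian. If all center exponents of $m$ are negative, it holds with $\varphi=\frac1N\log\|Df^N|E^c\|$ for large $N$, and if they are all positive it holds in the same way for $f^{-1}$. For the special systems treated in \cite{D1, D2, TZ}, those papers give faster rates than Corollary \ref{cor:poly}.

\end{document}
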